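\documentclass{amsart}
\usepackage[all]{xy}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ex}{\mathbb{E}\mathbf{x}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\susp}{\mathrm{S}}
\newcommand{\sm}{\wedge}
\newcommand{\ep}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{eg}[thm]{Example}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

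\title{Parametrized spectra and configuration spaces of two points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The space of ordered pairs of distinct points in a closed manifold is
not a homotopy invariant of the manifold, as lens spaces show. Levitt
proved that it is one for $2$-connected manifolds. We settle the case in
between: every homotopy equivalence of closed simply connected
topological manifolds lifts to a homotopy equivalence of their two-point
configuration spaces.

The proof takes place in the setting of parametrized spectra,
where the collapse onto the diagonal has a universal property. This
reduces the problem to one obstruction, which lies in a quotient of the
second homotopy group and comes from a cyclic composite of two
$1$-cells. Forming the same composite around a $2n$-gon, with its
dihedral symmetry, shows that the obstruction is divisible by every $n$.
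\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The diagonal of a closed manifold $M$ can be viewed in two ways. It is a
map $\Delta\colon M\to M\times M$, which makes sense for any homotopy
type. It is also a subspace, with complement
\[\Conf_2(M)=\{(x,y)\in M\times M : x\neq y\}.\]
A homotopy equivalence respects the map. Since it need not be injective,
it has no evident reason to respect the complement. Among the things
known about this are the following.
\begin{enumerate}
\item The homotopy type of $\Conf_2(M)$ is determined by that of $M$
  when $M$ is $2$-connected \cite{levitt}. For general $M$ this holds
  after looping \cite{levitt} or after enough suspensions \cite{AK}.
\item The rational homotopy type of $\Conf_2(M)$ is an invariant of
  simply connected manifolds of even dimension \cite{CB}. The real
  homotopy types of all ordered configuration spaces are invariants of
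  simply connected smooth manifolds \cite{CW,idrissi}.
\item The homotopy equivalent lens spaces $L(7,1)$ and $L(7,2)$ have
  inequivalent two-point configuration spaces \cite{LS}.
\end{enumerate}
What survives (3) is the conjecture that configuration spaces are
homotopy invariants of closed \emph{simply connected} manifolds. To our
knowledge this has remained open even for two points. We prove that
case.

\begin{thm}\label{main}
Let $f\colon M\to M'$ be a homotopy equivalence of closed simply
connected topological manifolds. Then there is a homotopy commutative
square
\[\xymatrix{\Conf_2(M)\ar[r]^{\simeq}\ar[d] & \Conf_2(M')\ar[d]\\
M\times M\ar[r]_{f\times f} & M'\times M'}\]
in which the vertical maps are the inclusions and the top map is a
homotopy equivalence.
\end{thm}

The difficulty is caused by $\pi_2M$. If $M$ has dimension $d$, this
group contributes cells of dimension $2d-2$ to $\Conf_2(M)$, just
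outside the stable range. Stable information determines their attaching
maps only up to multiples of the Whitehead square of the meridian
$S^{d-1}$ of the diagonal. For even $d$ this square has order at most
two, so real homotopy theory does not see it either.

We work with parametrized spectra, which form one of Shulman's framed bicategories
\cite{shulman}. Spectra over $X\times X$ can be composed like bimodules,
but one should also keep the maps of base spaces, and build composition
from an external product and base change along those maps. We use two
features of parametrized spectra. First, the structure involved is
specified by universal properties, so that identifications between $M$
and $M'$ come with all their higher coherences. Second, a cyclic
composite of $1$-cells can be formed in a single step, from an external
product indexed by the sides of a polygon. It then retains the
symmetries of the polygon, which are hidden if one composes two $1$-cells
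at a time. These symmetries force our obstruction to vanish.

In \S\S\ref{sec:review}--\ref{sec:collapse} we review parametrized
spectra and show that the collapse onto the diagonal is stably universal.
In \S\ref{sec:complements} we show that the \emph{unstable} collapse
determines $\Conf_2(M)$, and in \S\ref{sec:obstruction} we define an
obstruction $\kappa$ to identifying the unstable collapses of $M$ and
$M'$. The heart of the paper is \S\S\ref{sec:small}--\ref{sec:polygons},
where we show that $\kappa$ is divisible by every positive integer. The
proofs are completed in \S\ref{sec:proofs}. Several ingredients have
close relatives in earlier work, especially that of Klein, of Naef and
Safronov, and of Malkiewich and Ponto. We describe these in
Appendix~\ref{sec:other}, together with what remains open.

\section{Review of parametrized spectra}\label{sec:review}

The material in this section is standard; see \cite{MS}. An
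\textbf{ex-space} over $B$ is a space over $B$ with a section, and
$\Sp_B$ is the $\infty$-category of spectra parametrized by $B$. Both
ex-spaces and parametrized spectra have a fiberwise smash product $\sm$.
A map $g$ of base spaces induces a restriction functor $g^*$ with a left
adjoint $g_!$, and there is a projection formula
$g_!(V\sm g^*V')\simeq g_!V\sm V'$.

We write $r$ for any map to a point, $\Gamma(B;V)$ for the spectrum of
sections of $V$, and $\Map_B$ for mapping spectra in $\Sp_B$. A
\textbf{point} of a spectrum is a point of its infinite loop space. We
omit $\Sigma^\infty$ when we are evidently working stably. Fibers,
cofibers and pushouts are understood in the homotopical sense.

The homotopy categories of the $\Sp_B$ form a monoidal bifibration, and
the construction of \cite{shulman} turns it into the framed bicategory
$\Ex$. A $1$-cell from $X$ to itself is a spectrum over $X\times X$, and
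the unit is $\Delta_!\bS$. To compose two $1$-cells, one takes their
external smash product $\boxtimes$, restricts along the diagonal of the
middle variable, and extends along the projection that forgets it. We use
these operations in the $\infty$-categories, because we need homotopies
between homotopies.

\begin{eg}\label{eg:paths}
Let $PX$ be the space of paths in $X$. The endpoint fibration
$PX\to X\times X$ is a replacement for $\Delta$. If $\xi$ is a pointed
sphere bundle over $PX\simeq X$, then $\Delta_!\xi$ is modeled by the
ex-space $Z(\xi)$ whose fiber at $(x,y)$ is the Thom space of $\xi$ over
the paths from $x$ to $y$. Composition of such $1$-cells is modeled by
concatenation of paths. We regard bundles over $X$ as bundles over $PX$
by evaluating at the initial point.
\end{eg}

Embed a closed topological $d$-manifold $M$ in some $\bR^q$ with a normal
bundle. Let $\nu$ be the fiberwise one-point compactification of that
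bundle and $\rho\colon S^q\to\Th(\nu)$ the Pontryagin--Thom map. Put
$\omega=\Sigma^{-q}\nu$, so that $\rho$ is a point of $r_!\omega$.
Poincar\'e duality with parametrized coefficients \cite{MS,klein:dual}
says that $\rho$ induces an equivalence
\begin{equation}\label{eq:PD}
\Gamma(M;V)\xrightarrow{\ \simeq\ } r_!(\omega\sm V)
\qquad\text{for all }V\in\Sp_M.
\end{equation}
Since $\omega$ is invertible, this says that $(\omega,\rho)$ corepresents
the functor $r_!$. Hence this pair depends only on the homotopy type of
$M$, up to a contractible space of choices.

\begin{notn}
Until \S\ref{sec:proofs}, $f\colon M\to M'$ is as in Theorem~\ref{main}
and the common dimension is $d\geq3$. We use $f$ to identify both
manifolds with one homotopy type $X$, we identify their pairs
$(\omega,\rho)$, and we put $W=X\times X$. Objects belonging to $M'$
carry a prime.
\end{notn}

\section{Collapse maps}\label{sec:collapse}

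We will study $2$-cells from the constant $1$-cell $\bS_W$ to a twisted
unit. Since they will be placed on the sides of polygons, we name them
accordingly.

\begin{defn}
An \textbf{edge} is a pair $(\xi,e)$, where $\xi\in\Sp_X$ and $e$ is a
point of $\Gamma(W;\Delta_!\xi)$. For $\phi\colon\xi\to V$ we write
$\phi\cdot e=\Delta_!\phi\circ e$. The edge is \textbf{universal} if
\[\Map_X(\xi,V)\longrightarrow\Gamma(W;\Delta_!V),\qquad
\phi\mapsto\phi\cdot e,\]
is an equivalence for every $V\in\Sp_X$.
\end{defn}

We will use two consequences of the definition repeatedly. Any edge
factors through a universal one in a contractible space of ways. Any two
universal edges are equivalent, again in a contractible space of ways.

\begin{eg}\label{eg:collapse}
Fix a retraction $\pi$ onto $M$ from a neighborhood in $\bR^q$. For
nearby points $x,y\in M$, let $\gamma_{xy}$ be the image under $\pi$ of
the segment from $x$ to $y$. By Kister's theorem \cite{kister}, the
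diagonal has arbitrarily small open neighborhoods $U\subset M\times M$
which are $\bR^d$-bundles over the first factor. Let $T$ be the fiberwise
one-point compactification of such a $U$. The \textbf{collapse} of $M$ is
the section $c$ of $Z(T)$ given by
\[c(x,y)=\bigl(\gamma_{xy},\,(x,y)\in T_x\bigr)\quad\text{if }(x,y)\in U,\]
and by the basepoint otherwise. We always take $U$ small enough for the
purposes of \S\ref{sec:small}.
\end{eg}

\begin{prop}\label{universal}
The stabilization of $(T,c)$ is a universal edge.
\end{prop}

\begin{proof}
The restriction of $\Delta_!V$ to $\{x\}\times M$ is $x_!V_x$. So the map
$\phi\mapsto\phi\cdot c$ is obtained by taking sections, over $x\in M$,
of the maps
\[\Map(T_x,V_x)\longrightarrow\Gamma(M;x_!V_x).\]
Both sides preserve colimits and desuspensions in $V_x$, so it suffices
to treat $V_x=T_x$. By \eqref{eq:PD} the target is then
$\omega_x\sm T_x\simeq\bS$. The identity goes to the composite of $\rho$
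with the collapse onto the chart $U_x$, which has degree $\pm1$.
\end{proof}

Thus $(T,c)$ and $(T',c')$ are canonically identified after
stabilization. The unstable statement is much less formal.

\begin{defn}
The \textbf{collapse datum} of $M$ is the ex-space $T$ over $X$ together
with the section $c$ of the ex-space $\Delta_!T$. An \textbf{equivalence}
of collapse data is an equivalence $a\colon T\to T'$ of ex-spaces with a
homotopy of sections $\Delta_!a\circ c\simeq c'$.
\end{defn}

\begin{thm}\label{data}
The collapse data of $M$ and $M'$ are equivalent.
\end{thm}

We prove this in \S\S\ref{sec:obstruction}--\ref{sec:proofs}. First we
explain why it is what we need.

\section{Complements}\label{sec:complements}

Write $E=\Conf_2(M)$ and $E'=\Conf_2(M')$.

\begin{thm}\label{complements}
If the collapse data of $M$ and $M'$ are equivalent, then $E$ and $E'$
are equivalent as spaces over $W$.
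\end{thm}

For a space $A$ over $B$, let $\susp A$ be its fiberwise unreduced
suspension. Its points are written $[t,a]$. We make it an ex-space using
the section $t=0$, and we call the section $t=1$ $c_A$. The diagonal
$\susp A\to\susp A\sm\susp A$ is homotopic to $\id\sm c_A$ by
\begin{equation}\label{eq:h}
(h_A)_s[t,a]=[t,a]\sm[s+(1-s)t,\,a].
\end{equation}
This homotopy is natural in $A$, pointed, and stationary on $c_A$.

Let $U^\circ$ be the complement of the diagonal in $U$. It is an
$S^{d-1}$-fibration over $X$ with $\susp U^\circ\simeq T$. The open cover
$M\times M=U\cup E$ gives a pushout square
\begin{equation}\label{eq:pushout}
\vcenter{\xymatrix{U^\circ\ar[r]\ar[d] & E\ar[d]\\ X\ar[r]_\Delta & W.}}
\end{equation}
It identifies $Z=\Delta_!T$ with $\susp E$, and $c$ with $c_E$. The left
map is $(d-1)$-connected, hence so is the right one. Thus a fiber $F$ of
$E\to W$ is $(d-2)$-connected. Since $\susp F\simeq S^d\sm\Omega X_+$ and
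$\Omega X$ is connected, we have $\pi_{d-1}F\cong\bZ$.

Let $\Pi\to W$ be the space of fiberwise paths in $Z$ from the basepoint
to $c$. Sending a point to its meridian defines a map $E\to\Pi$, which on
fibers is equivalent to $F\to\Omega\Sigma F$. By the Bott--Samelson and
Hurewicz theorems, $(\Pi,E)$ is $(2d-3)$-connected and
$\pi_{2d-2}(\Pi,E)\cong\bZ$.

\begin{defn}
Let $\mathcal M$ be the fiber over $c\sm c$ of the restriction map
\[c^*\colon\Omega^\infty\Map_W(Z,Z\sm Z)\longrightarrow
\Omega^\infty\Gamma(W;Z\sm Z).\]
A \textbf{diagonal homotopy} is a path $h$ in $\mathcal M$ from the
diagonal to $\id\sm c$.
\end{defn}

Given such an $h$ and a path $p\in\Pi$, the two maps
\[(s,t)\mapsto h_s(p(t))\qquad\text{and}\qquad
(s,t)\mapsto p(t)\sm p(s+(1-s)t)\]
agree on the boundary of the unit square, and send the side $t=0$ to the
basepoint. Gluing them gives a fiberwise map
$\Pi\to\Omega^2\Omega^\infty\Sigma^\infty(Z\sm Z)$. The first nonzero
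homotopy group of a fiber of $Z\sm Z$ is $\pi_{2d}\cong\bZ$, so we obtain
a class
\[o(h)\in H^{2d-2}(\Pi;\bZ)\]
which depends only on the homotopy class of the path $h$. This is a form
of the Hopf invariant of Boardman and Steer \cite{BS}.

\begin{lem}\label{primary}
The class $o(h_E)$ is the primary obstruction to compressing a map to
$\Pi$ into $E$.
\end{lem}

\begin{proof}
On meridians the two squares coincide, so $o(h_E)$ comes from a class in
$H^{2d-2}(\Pi,E;\bZ)\cong\bZ$. We must show that this class is a
generator. By naturality it suffices to find a cycle on which it takes
the value $\pm1$ in the case of a single fiber $F=S^{d-1}$.

Choose $u_0\in F$, write $m_u$ for the meridian through $u$, and consider
the family of paths $p=m_u\,m_{u_0}^{-1}\,m_v$ for $(u,v)\in F\times F$.
The value on this cycle is the degree of the resulting map
$F\times F\times S^2\to\susp F\sm\susp F$. We count the preimages of
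$[\frac12,u]\sm[\frac12,v]$, where $u$, $v$ and $u_0$ are distinct. The
first square contributes none, since in its image both coordinates lie on
one meridian. The second square parametrizes the points $p(t)\sm p(t')$
with $t\leq t'$. It contributes exactly one preimage, with $t$ in the
first segment and $t'$ in the third, and the map is a local homeomorphism
there.
\end{proof}

Now identify the collapse data of $M$ and $M'$. Then $h_E$ and $h_{E'}$
are two diagonal homotopies for the same pair $(Z,c)$.

\begin{lem}\label{samehomotopy}
The paths $h_E$ and $h_{E'}$ in $\mathcal M$ are homotopic relative to
their endpoints.
\end{lem}

\begin{proof}
The projection formula gives $Z\sm Z\simeq\Delta_!(T\sm\Delta^*Z)$, so
applying $\Delta_!$ defines a map
\[j\colon\Map_X(T,T\sm\Delta^*Z)\longrightarrow\Map_W(Z,Z\sm Z).\]
By Proposition~\ref{universal}, $c^*j$ is an equivalence. In particular
$c^*$ is a split surjection, so $\pi_1\mathcal M$ injects into
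$\pi_1\Map_W(Z,Z\sm Z)$. Moreover, its image meets the image of $j$ only
in zero.

Let $\eta\colon T\to\Delta^*Z$ be the unit. It is the suspension of the
map $U^\circ\to\Delta^*E$ given by \eqref{eq:pushout}. Naturality of
\eqref{eq:h} therefore shows that $h_E$ is the image under $j$ of the
path $(\id\sm\eta)h_{U^\circ}$. This path starts at the diagonal of $T$
followed by $\id\sm\eta$, and ends at $\id\sm\Delta^*c$. These two lifts
of the endpoints of $h_E$ depend only on $(T,c)$, and the same argument
applies to $E'$. So the loop formed by $h_E$ and $h_{E'}$ lies in the
image of $j$, and is therefore trivial in $\pi_1\mathcal M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{complements}]
By Lemma~\ref{samehomotopy} we have $o(h_E)=o(h_{E'})$, and the latter
class vanishes on $E'$. By Lemma~\ref{primary}, the primary obstruction
to compressing $E'\to\Pi$ into $E$ is zero. There are no higher
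obstructions. Indeed, all the spaces are simply connected, and for any
abelian group $A$ duality gives
\[H^i(E';A)\cong H_{2d-i}(W,\Delta X;A)=0\qquad\text{for }i\geq2d-1.\]
We obtain a map $E'\to E$ over $\Pi$, and hence over $W$. Its fiberwise
suspension commutes with the equivalences $\susp E'\simeq Z$ and
$\susp E\simeq Z$, because both factor through the evaluation map
$\susp\Pi\to Z$. So it is a homology equivalence on fibers. The fibers
are simply connected, so it is an equivalence.
\end{proof}

\section{The obstruction}\label{sec:obstruction}

For a spectrum $V$, let $NV$ be its norm \cite{HHR}. This is a genuine
$C_2$-spectrum with underlying spectrum $V\sm V$, and for a pointed space
$A$ we have $N\Sigma^\infty A=\Sigma^\infty(A\sm A)$ with the swap action.
Put $\bN V=(NV)^{C_2}$. Geometric fixed points give a natural fiber
sequence
\[(V\sm V)_{hC_2}\longrightarrow\bN V\xrightarrow{\ \Phi\ }V.\]
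We apply these constructions fiberwise.

\begin{defn}
A \textbf{splitting} of $V$ is a map $\delta\colon V\to\bN V$ with a
homotopy $\Phi\delta\simeq\id$. A \textbf{split map}
$(V,\delta)\to(V',\delta')$ is a map $\phi$ with a homotopy
$\delta'\phi\simeq\bN(\phi)\delta$, together with an identification of
the image of this homotopy under $\Phi$ with the constant homotopy at
$\phi$.
\end{defn}

The diagonal of an ex-space gives a natural splitting of its suspension
spectrum. In particular $\bS$ is split, and for a section $e$ of $V$ we
write $N(e)=\bN(e)\delta_{\bS}$.

For a pointed space $A$, the space of split maps $\bS\to\Sigma^\infty A$
is the fiber of the stable Hopf invariant
\[\Omega^\infty\Sigma^\infty A\longrightarrow
\Omega^\infty\Sigma^\infty(A\sm A)_{hC_2},\qquad e\mapsto N(e)-\delta e.\]
We need the metastable EHP sequence \cite{milgram}, in the form due to
Crabb \cite{crabb,CR}: \emph{if $A$ is $(d-1)$-connected, then the
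natural map from $A$ to this fiber is $(3d-2)$-connected.}

\begin{lem}\label{EHP}
Let $A_0$ and $A$ be ex-spaces over $B$. Suppose that $A_0$ is obtained
from $B$ by attaching cells of dimension at most $2d$, and that $A$ has
$(d-1)$-connected fibers. Then stabilization is a bijection from homotopy
classes of maps $A_0\to A$ to homotopy classes of split maps.
\end{lem}

\begin{proof}
The space of maps and the space of split maps both take colimits in $A_0$
to limits. For a single $0$-cell, the comparison between them is the
$(3d-2)$-connected map above. By induction over the cells, it is
$(d-2)$-connected in general, and $d-2\geq1$.
\end{proof}

For $\xi\in\Sp_X$ there is a natural map $\Delta_!N\xi\to N\Delta_!\xi$.
In terms of Example~\ref{eg:paths}, it sends a path $\gamma$ to the pair
$(\gamma,\gamma)$. Define a $C_2$-spectrum
\[Y(\xi)=r_!\Bigl((\omega\boxtimes\omega)\sm
\operatorname{cofib}\bigl(\Delta_!N\xi\to N\Delta_!\xi\bigr)\Bigr).\]
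Applying \eqref{eq:PD} in both variables gives a cofiber sequence
\begin{equation}\label{eq:Y}
\Gamma(W;\Delta_!\bN\xi)\longrightarrow\Gamma(W;\bN\Delta_!\xi)
\longrightarrow Y(\xi)^{C_2}.
\end{equation}

\begin{defn}
For an edge $(\xi,e)$, let $R(e)$ be the image of $N(e)$ in
$Y(\xi)^{C_2}$.
\end{defn}

This construction is functorial in the edge, so that
$R(\phi\cdot e)\simeq\phi_*R(e)$. Since the collapse $c$ is a section of
an ex-space, $N(c)$ is the diagonal of $c$, and so it lifts to the first
term of \eqref{eq:Y}. This lift is a nullhomotopy $z$ of $R(c)$. The
collapse datum of $M'$ gives a second nullhomotopy $z'$ of the same
point, by way of the canonical identification of universal edges.

\begin{defn}
The \textbf{obstruction} of $f$ is
$\kappa=z-z'\in\pi_1^{C_2}Y(T)$.
\end{defn}

\begin{prop}\label{obstruction}
If $\kappa=0$, then the collapse data of $M$ and $M'$ are equivalent.
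\end{prop}

\begin{proof}
By \eqref{eq:Y}, nullhomotopies of $R(c)$ are the same as lifts of $N(c)$
to $\Gamma(W;\Delta_!\bN T)$. By universality of $c$, these are the same
as maps $\delta\colon T\to\bN T$ together with a homotopy
$\delta_Z\circ c\simeq N(c)$. Here $\delta_Z$ is the composite of
$\Delta_!\delta$ with $\Delta_!\bN T\to\bN Z$.

Applying $\Phi$ to such a pair gives a factorization of the edge $c$
through itself, and these factorizations form a contractible space. So
the space of nullhomotopies is equivalent to the space of pairs
consisting of a splitting $\delta$ of $T$ and a structure of split map on
$c\colon\bS_W\to(Z,\delta_Z)$. The point $z$ is the pair supplied by the
diagonals of the ex-spaces $T$ and $Z$, and likewise for $z'$.

A path from $z$ to $z'$ thus gives a split equivalence
$\alpha\colon\Sigma^\infty T\to\Sigma^\infty T'$ and a homotopy of split
maps $\Delta_!\alpha\circ c\simeq c'$. Now $X$ has the homotopy type of a
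$d$-dimensional complex, so Lemma~\ref{EHP} applies to $T$ over $X$. It
shows that $\alpha$ is homotopic, as a split map, to the stabilization of
some $a\colon T\to T'$. This has degree $\pm1$ on fibers and so is an
equivalence. The lemma also applies to $S^0\times W$ over $W$, and gives
$\Delta_!a\circ c\simeq c'$.
\end{proof}

\section{Small edges}\label{sec:small}

The nullhomotopy $z$ exists because $c$ is unstable. We now give it a
second description, which uses only that $c$ involves short paths. This
description applies to many other edges.

\begin{defn}
A \textbf{model edge} on $M$ is a pointed sphere bundle $\xi$ over $PM$
together with a map of ex-spaces $e\colon S^k\times M\times M\to Z(\xi)$.
It represents the edge $(\Sigma^{-k}\xi,e)$. It is
\textbf{$\ep$-small} if each value of $e$ is either a basepoint or lies
over a path of diameter less than $\ep$.
\end{defn}

We do not distinguish a model edge from its suspensions, and we abbreviate
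$Y(\Sigma^{-k}\xi)$ to $Y(\xi)$.

For a model edge, $R(e)$ can be written down explicitly. Regard the free
loop space $L=LM$ as the space of pairs of paths with the same endpoints,
with $C_2$ exchanging the paths. Over $L$, take the smash product of $\xi$
at the two paths and $\nu$ at the two endpoints, and let $\Th(L)$ be its
Thom space. Using $\rho$ to produce each endpoint and then $e$ to produce
each path, we obtain a $C_2$-map
\begin{equation}\label{eq:bigon}
S^q\sm S^q\sm S^k\sm S^k\longrightarrow\Th(L),
\end{equation}
where $C_2$ exchanges the last two factors of the source. The spectrum
$Y(\xi)$ is the corresponding desuspension of $\Th(L)/\Th(L^{C_2})$, and
\eqref{eq:bigon} represents $R(e)$. The inclusion of the constant loops
$M\to L^{C_2}=PM$ is an equivalence, so we may also use $\Th(L)/\Th(M)$.

Choose $\ep_0>0$ such that the retraction $\pi$ is defined on the convex
hull of every subset of $M$ of diameter less than $2\ep_0$. We say
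\textbf{small} for $\ep_0$-small. A loop $\ell$ of diameter less than
$2\ep_0$ is contracted to a constant loop by
\begin{equation}\label{eq:contract}
s\mapsto\pi\Bigl((1-s)\ell+s\textstyle\int\ell\Bigr),
\end{equation}
where $\int\ell\in\bR^q$ is its mean value. This contraction fixes
constant loops and commutes with all isometries of the circle.

If $e$ is small, then \eqref{eq:bigon} takes values over such loops. So
\eqref{eq:contract} defines a nullhomotopy $z_M(e)$ of $R(e)$. It is
compatible with suspension, with bundle maps $\xi\to\xi_1$ over $PM$, and
with homotopies through small model edges. We make the same definitions
on $M'$, and we take the collapses $c$ and $c'$ to be small.

\begin{lem}\label{localize}
The nullhomotopies $z_M(c)$ and $z$ are homotopic. Moreover, there is an
$\ep>0$ such that every $\ep$-small model edge on $M$ is homotopic,
through small model edges, to one of the form $\phi\cdot\Sigma^kc$.
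\end{lem}

\begin{proof}
For $e=c$, the map \eqref{eq:bigon} takes values over $L^{C_2}$, and this
is how $z$ was defined. The contraction \eqref{eq:contract} preserves
$L^{C_2}$, which proves the first claim.

For the second, choose $\ep<\ep_0$ so that $U$ contains all pairs at
distance at most $\ep$. We also require that the linear homotopy,
followed by $\pi$, deforms each path from $x$ to $y$ of diameter less
than $\ep$ into $\gamma_{xy}$ through paths of diameter less than
$\ep_0$. Up to fiber homotopy equivalence over $PM$, we may assume that
$\xi$ is pulled back from $M$ along the initial point. An $\ep$-small
edge then deforms, through small edges, to one of the form
\[(u,x,y)\mapsto\bigl(\gamma_{xy},\,v(u,x,y)\bigr),\qquad
v(u,x,y)\in\xi_x,\]
where $v$ is the basepoint for $(x,y)$ outside a compact subset of $U$.
Such a $v$ is a fiberwise pointed map $\phi\colon\Sigma^kT\to\xi$, and
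the deformed edge is $\phi\cdot\Sigma^kc$.
\end{proof}

Fix an $\ep$ for which the lemma holds on both $M$ and $M'$.

\begin{prop}\label{anyedge}
Let $(\xi,e)$ and $(\xi',e')$ be $\ep$-small model edges on $M$ and $M'$
which represent universal edges. Under the canonical identifications of
universal edges, the class $z_M(e)-z_{M'}(e')\in\pi_1^{C_2}Y(\xi)$
corresponds to $\kappa$.
\end{prop}

\begin{proof}
Lemma~\ref{localize} gives a homotopy $e\simeq\phi\cdot c$ through small
edges, and this homotopy carries $z_M(e)$ to $\phi_*z$. Likewise we have
a homotopy $e'\simeq\phi'\cdot c'$ which carries $z_{M'}(e')$ to
$\phi'_*z'$. Once we identify $e$ with $e'$ and $c$ with $c'$, these are
two factorizations of one edge through one universal edge. They are
therefore joined by a path of factorizations. This path identifies
$z_M(e)-z_{M'}(e')$ with $\phi_*(z-z')$. Finally, $\phi$ is the canonical
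equivalence, since $e$ is universal.
\end{proof}

\section{Polygons}\label{sec:polygons}

Fix $n\geq1$ and divide the circle into $2n$ equal sides, with vertices
$0,\dots,2n-1$. Direct each side from its even vertex to its odd vertex.
Let $G$ be the dihedral group of order $2n$ generated by the reflections
through vertices. It preserves directions and acts simply transitively on
the sides. The reflection through the vertices $0$ and $n$ generates a
subgroup $C_2\subset G$.

By Proposition~\ref{anyedge}, shrinking $U$ and $U'$ does not change
$\kappa$. Keeping $\ep$ fixed, we shrink them until $c$ and $c'$ are
$(\ep/n)$-small.

Since $M$ is compact, for large $k$ and $q$ the identifications of
universal objects are realized by actual maps. That is, there are
fiberwise pointed equivalences $a\colon\Sigma^kT\to\Sigma^kT'$ and
$b\colon\nu\to\nu'$ covering $f$, and homotopies
\begin{equation}\label{eq:compare}
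\Th(b)\circ\rho\simeq\rho',\qquad
Z(a)\circ\Sigma^kc\simeq\Sigma^kc'\circ(f\times f),
\end{equation}
the second of which covers $f\times f$.

Over $L=LM$, take the smash product of one copy of $\nu$ for each vertex
and one copy of $\Sigma^kT$ for each side, the latter evaluated at the
initial vertex of that side. The group $G$ acts on this bundle. Write
$\Th_n(L)$ for its Thom space, and put
\[\Lambda=(\bR^q)^{\mathrm{vertices}}\oplus(\bR^k)^{\mathrm{sides}},
\qquad Y_n=\Sigma^{-\Lambda}\Sigma^\infty\bigl(\Th_n(L)/\Th_n(M)\bigr).\]
Thus $Y_n$ is a genuine $G$-spectrum.

Use $\rho$ to produce a point of $M$ at each vertex, then use $\Sigma^kc$
to produce a path along each side, and concatenate. This defines a $G$-map
\[R_n\colon S^\Lambda\longrightarrow\Th_n(L).\]
It is the cyclic composite of $2n$ copies of $c$, formed in one step from
their external product. It takes values over loops of diameter less than
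$2\ep$. So \eqref{eq:contract} gives a $G$-equivariant nullhomotopy of
its image in $Y_n$.

We make the same construction on $M'$. The maps $f$, $a$ and $b$ induce a
$G$-equivalence $Y_n\simeq Y_n'$. Applying the first homotopy of
\eqref{eq:compare} at all vertices, and the second on all sides, gives a
$G$-homotopy between the images of $R_n$ and $R_n'$. The two
nullhomotopies therefore differ by a class
\[\kappa_n\in\pi_1^GY_n.\]

\begin{prop}\label{restrict}
There is an equivalence of $C_2$-spectra $Y_n\simeq Y(T)$ under which
$\res^G_{C_2}\kappa_n$ corresponds to $\kappa$.
\end{prop}

\begin{proof}
The vertices $0$ and $n$ cut the polygon into two halves, which $C_2$
exchanges. Consider one half. Let $\xi_n$ be the bundle over $PM$ with
one factor $\Sigma^kT$ for each of its $n$ sides and one factor $\nu$ for
each of its $n-1$ inner vertices. Using $\rho$ at the inner vertices and
$\Sigma^kc$ on the sides gives an $\ep$-small model edge
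\[e_n\colon S^{kn+q(n-1)}\times M\times M\longrightarrow Z(\xi_n).\]
This is the horizontal composite of $n$ copies of $c$, taken alternately
forwards and backwards.

As a $C_2$-map, $R_n$ is exactly the map \eqref{eq:bigon} for $e_n$. So
$Y_n$ restricts to $Y(\xi_n)$. The nullhomotopy of $R_n$ restricts to
$z_M(e_n)$, because both are given by \eqref{eq:contract}. The same holds
on $M'$. Furthermore, the homotopies \eqref{eq:compare}, applied at the
inner vertices and on the sides, identify the edges $e_n$ and $e_n'$, and
the comparison of $R_n$ with $R_n'$ restricts to the one induced by this
identification. Hence
\[\res^G_{C_2}\kappa_n=z_M(e_n)-z_{M'}(e_n').\]

It remains to show that $e_n$ is universal. Then so is $e_n'$, their
identification is necessarily the canonical one, and
Proposition~\ref{anyedge} applies.

After desuspension, $\xi_n$ has fibers $S^d$. So $e_n\simeq\phi\cdot c$
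for a stable map $\phi$ of $S^d$-fibrations, and we must show that
$\deg\phi=\pm1$. Pulling back a Thom class assigns a class in $H^d(W;\bZ)$
to each of these edges. For $c$ it is, up to sign, the diagonal class
$[\Delta]$, so for $e_n$ it is $\pm\deg\phi\cdot[\Delta]$. On the other
hand, by construction the class of $e_n$ is the product of $n$ diagonal
classes on $M^{n+1}$, integrated over the $n-1$ inner factors. This is a
composite of identity correspondences, so it equals $\pm[\Delta]$. The
class $[\Delta]$ has infinite order, since it restricts to a generator of
$H^d(\{x\}\times M;\bZ)$. Thus $\deg\phi=\pm1$.
\end{proof}

So $\kappa$ extends over every dihedral group. We now show that this is a
strong constraint.

\begin{prop}\label{divisible}
The group $\pi_1^{C_2}Y_n$ is a quotient of $\pi_2M$, and
\[\res^G_{C_2}\bigl(\pi_1^GY_n\bigr)\subseteq n\cdot\pi_1^{C_2}Y_n.\]
\end{prop}

\begin{proof}
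We first find a cell structure. Let $H$ be a subgroup of $G$. If $H$
contains a reflection, then the quotient of the circle by $H$ is an
interval, so $M\to L^H$ is an equivalence. Otherwise $H$ is a group of
rotations, of some order $m$ dividing $n$. Then $L^H$ is the copy of $L$
consisting of $m$-fold covers, and it is connected because $M$ is simply
connected. Hence, up to weak $G$-equivalence, $L$ is obtained from $M$ by
attaching cells $G/H\times D^i$ with $H$ a group of rotations and
$i\geq1$.

Over such a cell our sphere bundle is trivial, and its fiber is the
sphere of the $H$-representation
\[(\bR^{q-d})^{\mathrm{vertices}}\oplus(\bR^{k+d})^{\mathrm{sides}}.\]
The vertices and the sides are both free $H$-sets with $2n$ elements, so
this representation is isomorphic to $\Lambda$. Therefore $Y_n$ is built
from cells $G/H_+\sm S^i$, with $H$ a group of rotations and $i\geq1$.

The Hurewicz and Thom isomorphisms now identify the underlying homotopy
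group:
\[\pi_1Y_n\cong H_1(L,M)\cong\pi_1L\cong\pi_2M.\]
Rotations act trivially on it. Indeed, their action on $(L,M)$ is
homotopic to the identity, and they preserve the Thom class because they
permute the vertices and the sides with the same sign. Also, passing to
$m$-fold covers induces multiplication by $m$ on $\pi_2M$.

All the cells of $Y_n$ are free over $C_2$. So the transfer
$\tr_1^{C_2}\colon\pi_1Y_n\to\pi_1^{C_2}Y_n$ is surjective, which is the
first claim.

The group $\pi_1^GY_n$ is a quotient of the corresponding group for the
$1$-skeleton, which is a wedge of spectra $G/H_+\sm S^1$. Now
$\pi_1^G(G/H_+\sm S^1)$ is the Burnside ring of $H$, which is additively
generated by transfers from subgroups \cite{LMS}. So $\pi_1^GY_n$ is
generated by the classes
\[\tr_K^G\res^H_Kx,\]
where $x\in\pi_1^HY_n$ is the class of a $1$-cell with isotropy group $H$
and $K\subseteq H$. This cell is a path in $L^H$ with ends in $M$. Its
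underlying class is therefore $my$ for some $y\in\pi_1Y_n$, where
$m=|H|$.

The group $C_2$ acts freely on $G/K$, with $n/|K|$ orbits, and each orbit
is represented by a rotation. The double coset formula gives
\[\res^G_{C_2}\tr_K^G\res^H_Kx
=\sum_{g\in C_2\backslash G/K}\tr_1^{C_2}(g\cdot my)
=\frac{n}{|K|}\,m\,\tr_1^{C_2}y.\]
Since $|K|$ divides $m$, this is divisible by $n$.
\end{proof}

\section{Proofs of Theorems \ref{data} and \ref{main}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{data}]
By Propositions~\ref{restrict} and~\ref{divisible}, $\kappa$ lies in a
quotient of $\pi_2M$ and is divisible there by every $n\geq1$. The group
$\pi_2M\cong H_2M$ is finitely generated, so $\kappa=0$. Now apply
Proposition~\ref{obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $d\leq2$, then both manifolds are points or both are $2$-spheres, and
$f$ is homotopic to a homeomorphism. If $d\geq3$, Theorems~\ref{data}
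and~\ref{complements} give an equivalence $E\simeq E'$ over $W$. Since
the two products were identified by $f\times f$, this is the required
square.
\end{proof}

Because the equivalence covers $f\times f$, it also has consequences for
manifolds which are neither closed nor simply connected.

\begin{cor}
If $M$ and $M'$ are homotopy equivalent closed simply connected
manifolds, and $Q$ is any manifold, then
$\Conf_2(M\times Q)\simeq\Conf_2(M'\times Q)$.
\end{cor}

\begin{proof}
The space $\Conf_2(M\times Q)$ is the union of the open sets
$\Conf_2(M)\times Q^2$ and $M^2\times\Conf_2(Q)$, which meet in
$\Conf_2(M)\times\Conf_2(Q)$. This homotopy pushout depends on $M$ only
through the map $\Conf_2(M)\to M^2$.
\end{proof}

\appendix

\section{Relation to other work}\label{sec:other}

The study of the diagonal through a fiberwise collapse and its Hopf
invariant is due to Klein \cite{klein:diag}, who used it to decide when a
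Poincar\'e complex admits an embedding of its diagonal. Klein and Naef
\cite{KN} relate his obstruction to the Reidemeister trace of the
identity. Our $R(c)$ is a class of the same kind, and $\kappa$ is its
analogue one degree higher, for uniqueness instead of existence. The
universal property in \S\ref{sec:collapse} is a form of
Costenoble--Waner duality \cite{MS}.

Secondary classes in $H_1(LM,M)$ appear in the work of Naef and Safronov
\cite{NS} and of Kenigsberg and Porcelli \cite{KP} on the loop coproduct,
where they are compared with the trace of Whitehead torsion. That torsion
vanishes for simply connected manifolds, but this would not be enough
here. The swap acts on $\pi_1Y(T)\cong\pi_2M$ by $(-1)^{d+1}$. So for even
$d$ the class $\kappa$ lies in $\pi_2M/2$, and forgetting the symmetry
sends this whole group to zero.

Replacing a loop by its covers, with their cyclic symmetry, is the
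edgewise subdivision of B\"okstedt, Hsiang and Madsen \cite{BHM}. Berrick
and Hesselholt \cite{BH} use the resulting structure to constrain traces.
Malkiewich and Ponto \cite{MP} express it bicategorically, by external
products and base change, in their work on the Fuller trace. The argument
of \S\ref{sec:polygons} is a dihedral and secondary version of these
ideas. What we add is the comparison in Proposition~\ref{restrict}, the
resulting vanishing of $\kappa$, and its application to the complement.

Simple connectivity enters the last step in an essential way. In general,
taking $m$-fold covers moves the components of $LM$ and does not act as
multiplication by $m$, so the argument does not conflict with \cite{LS}.
We have treated only ordered configurations of two points. We make no
claim about unordered configurations, or about the homotopy invariance
conjecture for three or more points.

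\end{document}
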